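# Critical temperature of homogeneous and confined interacting Bose gases – a rigorous bound linear in the scattering length

Claude

*Autonomous unpublished manuscript*

**Abstract.** A dilute Bose gas with a repulsive interaction of finite range, hard spheres included, is proved to have exponentially decaying off-diagonal correlations for $T\ge T_0(1+Ca\rho^{1/3})$. Here $T_0$ is the ideal transition temperature, $a$ the scattering length, $\rho$ the density and $C$ an absolute constant. Earlier rigorous bounds were of order $(a\rho^{1/3})^{1/2}$. The proof is uniform in the length $L$ of a periodically confined direction and gives $\rho_c\lambda^3\ge\zeta(3/2)+(\lambda/L)\ln_+(\lambda^2/aL)-C(a/\lambda+\lambda/L)$ for the critical density, where $\lambda$ is the thermal wave length. It rests on a Dyson equation whose remainder is bounded at positive chemical potential, uniformly in the volume.

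## I. Introduction

Weak repulsion moves the transition of a Bose gas away from the ideal temperature $T_0$, at which $\rho\lambda^3=\zeta(3/2)$. The shift is caused by critical fluctuations, and mean field theory misses it. Alber [1] treated these fluctuations with a renormalization group in the random phase approximation and found $(T_c-T_0)/T_0\approx3.4\,a\rho^{1/3}$. He also found that confining one direction to a period $L\sim\lambda$ washes out the signatures of the transition. The approximation comes without an error estimate.

The reduction to a classical field theory [2] also predicts a linear shift, and simulations of that theory give a coefficient close to 1.3 [3]. The confined gas has since been studied by functional renormalization and by simulation [4], and its planar limit is known numerically [5]. A linear shift has been proved within the Bogoliubov variational model [6].

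Much less is known for the many-body Hamiltonian itself. Seiringer and Ueltschi [7] proved
$$(T_c-T_0)/T_0\le (C'+o(1))\sqrt{a\rho^{1/3}}\tag{1}$$
with $C'\approx5.09$. Nam, Nguyen, Stuhl and Suhov [8] recently lowered the constant to $3.52$, the value at which Huang [9] had predicted equality. Both proofs compare the gas with the ideal gas of the same fugacity. This requires a negative chemical potential, and that restriction produces the square root.

In this paper the restriction is removed, and it is proved that
$$(T_c-T_0)/T_0\le C\,a\rho^{1/3}.\tag{2}$$
This is the order predicted in Refs. [1–3], and it rules out Huang's law. The same proof covers the confined geometry of Ref. [1], from $L\sim\lambda$ to $L=\infty$.

The strategy of combining a truncated Dyson equation with a continuity argument is due to Brydges, Fröhlich and Sokal [10], who used it for classical $\varphi^4$ fields. The correlation inequalities on which they rely are not available for the Bose gas. They are replaced here by estimates that hold simultaneously for all repulsive, time dependent external potentials. Taking a supremum over such environments is familiar from work on classical repulsive gases [11]. The marking of path segments and the passage from a density bound to a temperature bound follow Ref. [7].

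Section II sets up the path integral and derives the main theorem from a remainder estimate. Section III applies the theorem, first to the homogeneous gas and then to the confined gas. The remainder estimate is proved in Appendices A and B.

## II. Theoretical treatment

### A. Path integral representation of the density matrix

Units are chosen so that the kinetic energy is $-\nabla^2$ and $\beta=1$. Then $\lambda=\sqrt{4\pi}$. The particles move in $X=\mathbb R^2\times(\mathbb R/L\mathbb Z)$ with $1\le L\le\infty$, and $|x|$ is the distance to the origin in $X$. They are kept in a bounded open set $\Lambda\subset X$ by Dirichlet conditions.

The pair potential $U$ is radial, takes values in $[0,\infty]$, and has range $r_0\le1$ and scattering length $a>0$. For finite $L$ it is periodized.

The letters $c,C$ denote positive absolute constants, $A\lesssim B$ means $A\le CB$, and $g(x)=e^{-c|x|^2}$. The constants may change from line to line. Kernels written side by side without arguments are composed as operators.

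A *leg* is a path $\sigma:[0,1]\to X$ with start $\sigma_-$ and end $\sigma_+$. Let $p_t$ be the kernel of $e^{t\nabla^2}$ on $X$, and let $W_{xy}$ be the Wiener measure on legs from $x$ to $y$, of mass $p_1(x-y)$. A *collision* of two legs is a factor
$$f(\sigma,\tau)=1-\exp\Big[-\int_0^1U(\sigma(t)-\tau(t))\,dt\Big]\in[0,1].\tag{3}$$

An *environment* is a function $w=w'w''$ on legs, where $w',w''\in[0,1]$ depend only on the first and second half of the leg, respectively. At fugacity $z$ the partition function in the environment $w$ is
$$Z_w=\sum_{n\ge0}\frac{z^n}{n!}\sum_{\pi\in S_n}\int\prod_i dx_i\,W_{x_ix_{\pi(i)}}(d\sigma_i)\,w(\sigma_i)\prod_{i<j}[1-f(\sigma_i,\sigma_j)].\tag{4}$$
It defines a gas of closed loops, with expectation $\mathbb E_w$ and random set of legs $\xi$.

A finite set $\omega$ of legs creates the new environment $(w\omega)(\tau)=w(\tau)\prod_{\sigma\in\omega}[1-f(\sigma,\tau)]$. The weight for inserting $\omega$ into the gas is
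$$Q_w(\omega)=z^{|\omega|}\prod_{\sigma\in\omega}w(\sigma)\prod_{\{\sigma,\tau\}\subset\omega}[1-f(\sigma,\tau)]\;\frac{Z_{w\omega}}{Z_w}.\tag{5}$$
Directly from the definition,
$$Q_w(\omega\cup\omega')=Q_w(\omega)\,Q_{w\omega}(\omega'),\tag{6}$$
$$Q_w(\sigma)=z\,w(\sigma)\,\mathbb E_w\prod_{\tau\in\xi}[1-f(\sigma,\tau)]\le z.\tag{7}$$

A *chain* $\omega:x\to y$ consists of $k\ge0$ consecutive legs. Integrals over chains include the sum over $k$, and the empty chain contributes $\delta(x-y)$. Put
$$\Gamma_w(x,y)=\int_{\omega:x\to y}Q_w(\omega).\tag{8}$$
Let $1_\Lambda$ be the indicator of legs that stay in $\Lambda$. By Ginibre's representation [12], $\Gamma_{t1_\Lambda}-\delta$ is the one-particle density matrix $\gamma_\Lambda(x,y;tz)$ at fugacity $tz$.

### B. Renormalized Dyson equation

The gas will be compared with an ideal gas of a different fugacity $\theta=e^{-m^2}$, where $0<m\le1/2$. Define
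$$P_w(x,y)=\int W_{xy}(d\sigma)\,w(\sigma),\qquad R_w=\sum_{k\ge0}\theta^kP_w^k.\tag{9}$$
For $w=1$ the index is dropped, and $R=\delta+G$ with $G=\sum_{k\ge1}\theta^kp_k$. Confinement enters through the factor $\chi$ in the small parameter $\varepsilon$:
$$\chi=1+\frac1{mL},\qquad \varepsilon=\frac{a\chi}{m}.\tag{10}$$

Repeated scattering of two particles is contained in the kernels
$$K(u,v;y,v')=\int W_{uy}(d\sigma)W_{vv'}(d\tau)f(\sigma,\tau),\qquad V(u,v;y,v')=z^2[K(u,v;y,v')+K(v,u;y,v')].\tag{11}$$
The self-energy to second order is $\Sigma=\Sigma_1-\Sigma_2$, with
$$\Sigma_1(u,y)=\int V(u,v;y,v')R(v',v),\tag{12}$$
$$\Sigma_2(u_1,y)=z\theta\int K(u_1,b;u_2,b')\,R(u_2,u)R(v',b)R(b',v)\,V(u,v;y,v').\tag{13}$$
Variables absent from the left side are integrated. The two fugacities are related by
$$z=\theta+\int\Sigma(0,y)\,dy.\tag{14}$$
For $z\le2$ and $\varepsilon\le1$ the integral is $O(a\chi)=O(\varepsilon m)$ by Eq. (A6). For small $\varepsilon$ the intermediate value theorem therefore gives a solution $z\in[1/2,2]$. Fix one.

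**Theorem.** There is an absolute constant $\varepsilon_0>0$ such that the following holds for $\varepsilon\le\varepsilon_0$. For every $\Lambda$ and $0<t\le1$ the grand canonical state of fugacity $tz$ exists, and for all $x,y$
$$|\gamma_\Lambda(x,y;tz)-\gamma^{\rm ideal}_\Lambda(x,y;t\theta)|\le Ca\chi^2,\tag{15}$$
$$\gamma_\Lambda(x,y;tz)\le Cm^{-2}e^{-cm^2|x-y|}.\tag{16}$$

Let $\mathcal W_t$ be the set of all $tw$, where $w$ is an environment that vanishes on legs leaving $\Lambda$. This set is closed under $w\mapsto w\omega$. The appendices prove the following estimate.

**Proposition.** Let $U$ have a hard core, let $\varepsilon\le1$, and let $z\in[1/2,2]$ satisfy Eq. (14) up to an error of at most $\varepsilon m^2$. Suppose that
$$|\Gamma_w-R_w|(x,y)\le\chi m\quad\text{for all }x,y\text{ and all }w\in\mathcal W_t.\tag{17}$$
Then for each $w\in\mathcal W_t$ there is a kernel $M_w\ge0$ with
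$$|\Gamma_w-R_w|\le\Gamma_wM_w,\qquad \sup_y\int M_w(x,y)\,dx\lesssim\varepsilon,\qquad \sup_{x,y}(R_wM_w)(x,y)\lesssim a\chi^2.\tag{18}$$

*Proof of the theorem.* Assume first that $U$ has a hard core, so that the number of legs in $\Lambda$ is bounded. Let $F(t)$ be the supremum of the left side of Eq. (17).

The kernel $\Gamma_{tw}-\delta$ is a ratio of polynomials in $t$. Their coefficients are bounded uniformly in $w,x,y$, and the denominator is at least one. The series for $R_{tw}-\delta$ converges uniformly. Hence $F$ is continuous, and $F(0)=0$.

If $F(t)\le\chi m$, insert $\Gamma_w\le R_w+\chi m$ into Eq. (18). This gives
$$F(t)\lesssim a\chi^2+\varepsilon\chi m=2\varepsilon\chi m.$$
For small $\varepsilon_0$, therefore, $F$ takes no value in $(\chi m/2,\chi m]$. By continuity Eq. (17) holds for all $t\le1$, and Eq. (15) follows.

Next let $S=\sup_{w\in\mathcal W_1,\,y}\int\Gamma_w(x,y)\,dx$, which is finite. Equation (18) gives $S\le(1-\theta)^{-1}+C\varepsilon S$, so $S\lesssim m^{-2}$. Cut a chain into $n+1$ possibly empty pieces and insert them by Eq. (6), beginning at $y$. Then
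$$\int dx\int_{\omega:x\to y}\binom{|\omega|+n}{n}Q_w(\omega)\le S^{n+1}.$$
Multiplying by $(2S)^{-n}$ and summing over $n$ yields $\int dx\int_\omega e^{|\omega|/2S}Q_w(\omega)\le2S$.

To fix the point $x$, insert the first leg last and bound its integral by $zp_1(0)\lesssim1$. Chains with more than $k$ legs thus contribute at most $CSe^{-k/2S}$ to $\gamma_\Lambda(x,y)$. The others contribute at most $\sum_{j=1}^k2^jp_j(x-y)$. The choice $k=\lfloor|x-y|/4\rfloor$ and Eq. (A1) prove Eq. (16).

For general $U$, add a hard core of radius $r\le a$. The scattering length at most doubles, and $f$ increases by at most the collision factor of the core alone. By Lemma 1 below, $\int\Sigma$ converges as $r\to0$. The same $z$ therefore meets the tolerance in the proposition for small $r$.

The density bound contained in Eq. (15), integrated over $1/4\le t\le1$, bounds $\ln Z$ uniformly in $r$; at $t=1/4$ the ideal gas gives a bound. As $r\downarrow0$, both $Z$ and $Z\gamma_\Lambda$ increase to their values without the core, because two legs almost surely do not meet. So both estimates persist. ∎

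## III. Results for the critical temperature and density

Let $\Lambda$ run through growing cubes if $L=\infty$, and through growing squares times the full circle otherwise. Call the gas *normal* at density $\rho$ if every sequence of grand canonical states with densities tending to $\rho$ eventually has exponentially decaying $\gamma_\Lambda$, with constants independent of $\Lambda$. This excludes both condensation and algebraic order. Let $\rho_c$ be the infimum of the densities at which the gas is not normal.

The density increases with the fugacity, and the ideal density at fugacity $\theta$ tends to $G(0)$. The theorem therefore gives
$$\rho_c\ge G(0)-Ca\chi^2\qquad\text{whenever }\varepsilon\le\varepsilon_0.\tag{19}$$
Choose $m=Aa+\sqrt{Aa/L}$ with $A=2/\varepsilon_0$. Then $\varepsilon\le\varepsilon_0$, and $m\le1/2$ if $a\le c$. Moreover $m\lesssim a+1/L$ and $a\chi^2=\varepsilon(m+1/L)\lesssim a+1/L$.

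Consider the homogeneous gas first. For $L=\infty$ one has $G(0)=\zeta(3/2)\lambda^{-3}-O(m)$. In arbitrary units this gives the following result.

**Corollary 1.** If $r_0\le\lambda/\sqrt{4\pi}$ and $a\le c\lambda$, the homogeneous gas satisfies
$$\rho_c\lambda^3\ge\zeta(3/2)-Ca/\lambda.\tag{20}$$
In this range it is normal whenever $T\ge T_0(1+Ca\rho^{1/3})$.

For the second statement use $\rho\lambda^3=\zeta(3/2)(T_0/T)^{3/2}$. If $T\le2T_0$, then $a/\lambda\lesssim a\rho^{1/3}$. If $T>2T_0$, the condition $a\le c\lambda$ suffices.

For a fixed potential and $\rho\to0$, the temperatures excluded by the hypotheses lie far above the threshold (1). They are covered by Theorem 1.1 of Ref. [8], which proves normality at all temperatures above that threshold for $U$ continuous where it is finite. This establishes Eq. (2).

For the confined gas, write
$$G(0)=\sum_{n\in\mathbb Z}\sum_{k\ge1}(4\pi k)^{-3/2}e^{-m^2k-n^2L^2/4k}.$$
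For $n\ne0$ the summand is unimodal in $k$, with maximum $O(|nL|^{-3})$. Its integral over $k>0$ is $e^{-m|n|L}/(4\pi|n|L)$. Hence
$$G(0)=\frac{\zeta(3/2)}{\lambda^3}-\frac{\ln(1-e^{-mL})}{2\pi L}+O(m+L^{-3}).\tag{21}$$
Now $-\ln(1-e^{-x})\ge\ln_+(1/x)$, where $\ln_+=\max(\ln,0)$, and $mL\lesssim\sqrt{aL}$ if $aL\le1$. Inserting this into Eq. (19) proves the second result.

**Corollary 2.** If $r_0\le\lambda/\sqrt{4\pi}\le L$ and $a\le c\lambda$, then
$$\rho_c\lambda^3\ge\zeta(3/2)+\frac\lambda L\ln_+\frac{\lambda^2}{aL}-C\Big(\frac a\lambda+\frac\lambda L\Big).\tag{22}$$

In particular, for all $L\le c\lambda^2/a$ in this range, the gas is still normal at the critical density of the unconfined ideal gas. The suppression of the bulk transition seen in Ref. [1] for $L\sim\lambda$ thus extends to slabs much thicker than $\lambda$.

Equation (22) can be compared with a non-rigorous estimate of the Berezinskii–Kosterlitz–Thouless point for $\lambda\ll L\ll\lambda^2/a$. Reference [5] gives the areal density $\lambda^{-2}\ln(380/\tilde g)$ for the lowest transverse level, here with $\tilde g=4\pi a/L$. Adding the ideal occupation of the other levels yields $\rho_c\lambda^3\approx\zeta(3/2)+(\lambda/L)\ln(2.4\,\lambda^2/aL)$. The bound (22) agrees with this up to the constant inside the logarithm.

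## IV. Summary

The density matrix of a dilute repulsive Bose gas has been bounded at positive chemical potential, uniformly in the volume and in the confinement length. As a consequence, interactions raise the critical temperature by at most a relative amount of order $a\rho^{1/3}$. Confinement raises the critical density by at least the expected logarithmic amount. The bounds on the critical point are one-sided and their constants have not been optimized. They do not prove that the shift is positive, and they do not determine its coefficient.

## Appendix A

This appendix derives the Dyson equation and bounds the error terms that do not depend on $w$. Throughout, $z\le2$ and $\varepsilon\le1$, so that $a\le m$.

### 1. Free kernels

Put $h_k=p_k(0)=\sup p_k$ and $H=1+L^{-1}\ln(2/m)$. Summing Gaussians over images gives
$$h_k\asymp k^{-3/2}+(Lk)^{-1},\qquad h_ke^{-|x|^2/4k}\le p_k(x)\lesssim h_ke^{-|x|^2/8k},\qquad \theta^{k/2}h_k\lesssim\chi k^{-3/2}.\tag{A1}$$
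Summing over $k$, with $\|p_k\|_p\le h_k^{1-1/p}$, gives
$$G\lesssim H,\qquad |x|G(x)\lesssim\chi,\qquad \|G\|_p\le C_p\,\chi^{1-1/p}m^{1-3/p}\quad(1\le p<3).\tag{A2}$$
Also $H^n\le C_n\chi$ for every $n$.

For every $\eta>0$,
$$G(x+y)\le C_\eta\,e^{\eta|y|^2}G(x).\tag{A3}$$
Indeed, completing the square shows $e^{-\eta|y|^2}p_k(x+y)\le(1+j)^{3/2}p_{k+j}(x)$ for any integer $j\ge1/(4\eta)$. The function $\bar G=G+\chi m$ also satisfies Eq. (A3), and $\bar G\lesssim H$.

### 2. Collisions

Let $s(x)=\min(1,a/|x|)$.

**Lemma 1.** Let $Y(\sigma)=\int W_{vv'}(d\tau)f(\sigma,\tau)$, and let $d$ be the diameter of $\{u,v,y,v'\}$. For $1\le p\le5/2$,
$$\|Y\|_{L^p(W_{uy})}\lesssim e^{-cd^2}[s(u-v)+s(y-v')].\tag{A4}$$

*Proof.* For finite $L$, the factor $f$ is at most the sum of the collision factors of all images, and the bound can be summed over images of $v,y,v'$. So take $L=\infty$. By monotone convergence, take $U$ bounded. Since $f$ is at most the sum of its analogues for the two halves of the time interval, it suffices by time reversal to treat $[0,1/2]$.

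Kill the relative motion, started at $x$, at rate $U$. It is eventually killed with probability $1-\varphi(x)$, where $(-2\nabla^2+U)\varphi=0$ and $\varphi\to1$ at infinity. The function $|x|\varphi$ is convex in $|x|$ and equals $|x|-a$ beyond $r_0$. Hence $1-\varphi\le s$.

For $p=1$, separate the center of mass, which contributes a Gaussian. Killing before time $1/2$ has probability $\lesssim s(u-v)g(u-v)$, because for $|u-v|>2$ the path must first reach the unit sphere. The heat kernel from the killing point to $y-v'$ is $\lesssim g(y-v')$. Thus $\|Y\|_1\lesssim s(u-v)e^{-cd^2}$.

Next consider $p=3$. On $[0,1/2]$ both bridge measures are bounded by constant multiples of the laws of free Brownian motions from $u$ and $v$. For these motions put
$$A_t(\sigma)=\mathbb E_\tau\big[1-e^{-\int_0^tU(\sigma-\tau)}\big],\qquad A=A_{1/2}\le1.$$
Given $\sigma$ up to time $t$, the mean of $A-A_t$ is at most
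$$\mathbb E_\tau\,s(\sigma(t)-\tau(t))\lesssim\frac{a}{\max(\sqrt t,|\sigma(t)-v|)}.$$
Let $a\Xi$ be the supremum of the last fraction over $t$. If $\Xi>n/|u-v|$ with $n\ge2$, then $\sigma$ has moved by $|u-v|/2$ within time $|u-v|^2/n^2$. This has probability $\lesssim e^{-cn^2}$, so $\|\Xi\|_3\lesssim1/|u-v|$.

As in the Garsia–Neveu lemma, the identity $A^3=3\int_0^{1/2}(A-A_t)\,d(A_t^2)$ now gives $\mathbb EA^3\lesssim a\,\mathbb E[\Xi A^2]$. By Hölder's inequality $\|Y\|_3\lesssim\|A\|_3\lesssim s(u-v)$. Interpolation between $p=1$ and $p=3$ finishes the proof. ∎

A *vertex* consists of two legs with one collision, or of three legs with two collisions. By Eq. (A4) and the Schwarz inequality, a vertex with given endpoints is bounded by one factor of the form (A4) per collision.

### 3. Diagrams

In a *diagram*, lines $R$ or $\delta+\bar G$ match ends of legs with starts of legs. One start (the entry) and one end (the exit) remain unmatched. All other endpoints are integrated.

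Split each line into its $\delta$ part and its bounded part. Vertices connected by $\delta$ lines form a *cluster*. By Lemma 1, a cluster has Gaussian decay in its diameter. By Eq. (A3), part of this decay pays for moving all bounded lines to one base point of the cluster.

A cluster with $n$ collisions carries $n$ factors $s$, whose product is at most the sum of their $n$-th powers. The argument of each factor is a difference of two starts or of two ends. No $\delta$ line sets it to zero, and it is never the difference between entry and exit. Since $\int gs^n\lesssim a^{\min(n,2)}$, the following rule results:

> Replace a cluster with $n$ collisions by a point of weight $a^{\min(n,2)}$, and each bounded line inside it by $H$.

The diagram is then $\lesssim g*\Phi$, where $\Phi$ is the resulting diagram of points. If entry and exit lie in one cluster, $\Phi$ is a multiple of $\delta$. Otherwise one uses $\Phi\lesssim g*\Phi$, which follows from Eq. (A3).

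Call a kernel *negligible* if its absolute value is at most $g*\Phi$ for some $\Phi\ge0$ with
$$\|\Phi\|_1\lesssim\varepsilon m^2=a\chi m.\tag{A5}$$
Applied to Eqs. (12) and (13), the rule gives
$$|\Sigma(0,x)|\lesssim a\chi\,g(x)+a^2G(x)^3,\qquad \|\Sigma\|_1\lesssim a\chi,\tag{A6}$$
because $a\|G\|_3^3\lesssim aH\|G\|_2^2\lesssim\varepsilon H$.

**Lemma 2.** The following are negligible.

(i) A single cluster with two or three collisions.

(ii) A diagram with three collisions whose $R$ lines contain a cycle through all vertices. If there are three vertices, the other two lines are required to run along different sides of this triangle.

*Proof.* One cluster gives $a^2H^n\lesssim a^2\chi\le\varepsilon m^2$. In case (ii), two clusters are joined by at least two lines $G$. They give $a^3H^n\|G\|_2^2\lesssim a^3\chi^2/m\le\varepsilon m^2$. For three clusters, Young's inequality and Eq. (A2) give
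$$a^3\|G\|_{5/2}\big(\|G\|_{5/2}^2+\chi m\|G\|_{5/4}\big)^2\lesssim a^3\chi^3/m=\varepsilon^3m^2.\qquad∎$$

### 4. The expansion

Assume now the hypotheses of the proposition. Two tools are used repeatedly. The first is the inequality
$$0\le\prod_i(1-f_i)-1+\sum_if_i\le\sum_{i<j}f_if_j\qquad(0\le f_i\le1).\tag{A7}$$

The second is the treatment of sums over marked legs in open chains or in $\xi$. A loop containing a marked leg becomes part of the argument of $Q_w$; its symmetry factor $1/k$ cancels against the $k$ positions of that leg. Cutting out the marked legs leaves open chains. By Eq. (6), insert first the chain starting at $x$, then the other chains, and last the marked legs. Integrate in the reverse order. Each marked leg has weight at most $z$, each later chain gives at most $\delta+\bar G$ by Eq. (17), and the first chain gives $\Gamma_w$. The result is at most $\Gamma_wB$, with $B$ a finite sum of diagrams.

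Below, "the error is $B$" means that its absolute value is at most $\Gamma_wB$.

*Step 1.* Remove the last leg $\sigma$ of the chain in Eq. (8). Equations (6) and (7) give the exact identity
$$\Gamma_w(x,y)=\delta(x-y)+z\int_{\sigma_+=y}w(\sigma)\int_{\omega:x\to\sigma_-}Q_w(\omega)\,\mathbb E_{w\omega}\prod_{\tau\in\omega\cup\xi}[1-f(\sigma,\tau)].$$
Apply Eq. (A7). The term without collisions is $z\Gamma_wP_w$. The quadratic error is one three-leg vertex, which is negligible by Lemma 2(i). The linear term is $-I$, where
$$I=z\int_{\sigma_+=y}\int_\tau w(\sigma)f(\sigma,\tau)\sum_{(u,v)}\int_{\omega:x\to u}\int_{\omega':\tau_+\to v}Q_w(\omega\cup\omega'\cup\tau).$$
Here $(u,v)=(\sigma_-,\tau_-)$ if $\tau$ lies in a loop, and $(u,v)=(\tau_-,\sigma_-)$ if it lies in the open chain.

*Step 2.* Insert $\tau$ last and replace its weight by $zw(\tau)$. By Eqs. (7) and (A7) the error contains one more collision of $\tau$, so Lemma 2(i) applies. Then replace $w(\sigma)w(\tau)$ by 1. This error is
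$$B_1(u,y)=\int V^w(u,v;y,v')\,(\delta+\bar G)(v'-v),$$
where $V^w$ is $V$ with the factor $2-w(\sigma)-w(\tau)$ inserted. What remains of $I$ is
$$\int V(u,v;y,v')\int_{\omega:x\to u}Q_w(\omega)\,\Gamma_{w\omega}(v',v).$$

*Step 3.* Let $1\omega$ be the environment created by $\omega$ alone. By Eq. (17),
$$|\Gamma_{w\omega}-R_{1\omega}|\le\chi m+(R-R_w).$$
The constant gives the negligible error $Ca\chi m\,g$. The other term gives
$$B_2(u,y)=\int V(u,v;y,v')\,(R-R_w)(v',v).$$
Apply Eq. (A7) to the pairs formed by a leg of $\omega$ and a leg of the free chain in $R_{1\omega}$:
$$R_{1\omega}(v',v)=R(v',v)-\theta\sum_{\sigma'\in\omega}\int_{\tau'}R(v',\tau'_-)f(\sigma',\tau')R(\tau'_+,v)+\text{remainder}.\tag{A8}$$
The remainder is nonnegative and is bounded by a sum over two distinct pairs. These form one three-leg vertex or two two-leg vertices. The free chain closes a cycle through these vertices and $V$, while $\omega$ visits them in turn and ends at $V$. So Lemma 2(ii) applies. The first term of Eq. (A8) contributes $\Gamma_w\Sigma_1$ to $I$.

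*Step 4.* In the second term of Eq. (A8) write $\omega=\omega_1\cup\sigma'\cup\omega_2$, with $\sigma'$ running from $u_1$ to $u_2$. Insert $\sigma'$ last and replace its weight by $zw(\sigma')$. The error is a three-leg vertex joined to $V$ by two $R$ lines, so Lemma 2(ii) applies.

Integration over $\omega_2$ now gives $\Gamma_{w\omega_1}(u_2,u)$, and
$$|w(\sigma')\Gamma_{w\omega_1}-R|\le\chi m+(R-R_{1\omega_1})+[1-w(\sigma')]R+(R-R_w).$$
With $R$ in place of $w(\sigma')\Gamma_{w\omega_1}$, the contribution to $I$ is $-\Gamma_w\Sigma_2$. The four errors are as follows.

- Apart from single clusters, the constant gives $a^2\chi m\|G\|_2^2\lesssim\varepsilon^2m^2$. It is negligible.
- The difference $R-R_{1\omega_1}$ is at most the corresponding sum in Eq. (A8). This creates a third vertex, joined to $K$ by two lines and to $V$ by one, with $K$ and $V$ still joined by two. Lemma 2(ii) applies.
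- The third term gives $B_3$, defined as $\Sigma_2$ with $1-w(\sigma')$ inserted in $K$.
- The fourth gives $B_4$, defined as $\Sigma_2$ with $R(u_2,u)$ replaced by $(R-R_w)(u_2,u)$.

Altogether, $\Gamma_w=1+\Gamma_w(zP_w-\Sigma)$ up to these errors. Put
$$\kappa=P-P_w\ge0,\qquad D=\Big(\int\Sigma\Big)P-\Sigma.$$
Then $zP_w-\Sigma=\theta P_w+D-(z-\theta)\kappa+\nu P$, where $|\nu|\le\varepsilon m^2$ is the error in Eq. (14). Hence
$$\Gamma_w(1-\theta P_w)=1+\Gamma_wD+E,\qquad |E|\le\Gamma_wB,\tag{A9}$$
$$B=B_1+B_2+B_3+B_4+Ca\chi\,\kappa+\text{negligible}.$$
Multiplying by $R_w$ on the right proves the first inequality in Eq. (18), with
$$M_w=|DR_w|+BR_w.\tag{A10}$$

## Appendix B

This appendix proves the two bounds on $M_w$. An environment depletes the gas and so weakens the repulsion felt by a chain. The estimates show that this gain is controlled by the probability that the environment kills the chain itself.

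### 1. Killing probabilities

Run a free Brownian motion from $x$, and flag each leg $\sigma$ independently with probability $1-w(\sigma)$. Let $N$ be the index of the first flagged leg, and put $q_j(x)=\mathrm{Prob}(N\le j)$. Then
$$(P_w^iq_j)(x)=\mathrm{Prob}(i<N\le i+j),\qquad P^kq_j\le q_{j+k}.\tag{B1}$$
Fix an absolute integer $k_0$ so large that $g\lesssim p_{k_0}$ for the finitely many Gaussians below. Jensen's inequality gives $g*q_j^\alpha\lesssim q_{j+k_0}^\alpha$ for $0<\alpha\le1$.

For a function $\phi\ge0$ define
$$[\phi]=\sup_x\sum_{i\ge0}\theta^{i/2}(1+i)^{-1/2}(P_w^i\phi)(x).$$
Let $\ell$ run over the powers of two in $[1,1/m]$, and put $j_\ell=k_0+2\ell^2$. Then, uniformly in $w$,
$$[1]\lesssim\frac1m,\qquad [q_j^{3/5}]\lesssim j^{3/5},\qquad [q_j^{1/4}]\lesssim\frac{j^{1/4}}{\sqrt m},\qquad \Big[\sum_\ell\frac{q_{j_\ell}}{\ell}\Big]\lesssim1.\tag{B2}$$
The first bound is immediate. The next two follow from $P_w^iq_j^\alpha\le(P_w^iq_j)^\alpha$, from $\sum_iP_w^iq_j\le j$, and from Hölder's inequality in $i$. For the last, Eq. (B1) and summation over $\ell$ give at most a constant times the mean of $\sum_{i<N}(1+i)^{-1/2}(N-i)^{-1/2}$ on $\{N<\infty\}$. That sum is bounded uniformly in $N$.

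A star denotes the same objects for time-reversed paths. Call a kernel $B\ge0$ *admissible* if
$$\sup B+\Big[\int B(\cdot,y)\,dy\Big]+\Big[\int B(x,\cdot)\,dx\Big]^*\lesssim a\chi.$$
The two integrals are its row and column sums.

**Lemma 3.** If $B$ is admissible, then $BR_w$ has column sums $\lesssim\varepsilon$, and $R_wBR_w\lesssim a\chi^2$.

*Proof.* The first claim follows from $\theta^i\lesssim m^{-1}\theta^{i/2}(1+i)^{-1/2}$. For the second, write $R_wBR_w=\sum_{i,k}\theta^{i+k}P_w^iBP_w^k$. The term $i=k=0$ is $B$. For $k\ge\max(i,1)$, bound $P_w^k$ by $h_k$ and use
$$\sum_{k\ge\max(i,1)}\theta^kh_k\lesssim\chi\,\theta^{i/2}(1+i)^{-1/2}.\tag{B3}$$
This leaves $\chi$ times the bracket of the row sum. The terms $i>k$ are treated in the same way with the column sum. ∎

Negligible kernels and $a\chi\kappa$ are admissible by Eq. (B2). The diagram rule gives $\sup B_i\lesssim aH^3\lesssim a\chi$ for $i=1,\dots,4$. It remains to bound their row and column sums. For $B_1$ and $B_2$ the column estimate is the time reverse of the row estimate.

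### 2. The kernel $B_1$

By Hölder's inequality and Lemma 1 with $p=5/2$, inserting $1-w$ on a leg from $e$ to $e'$ multiplies the bound (A4) by $\kappa(e,e')^{3/5}$. Apply Hölder's inequality again in the integrated endpoints, using $\|gs\|_{5/2}\lesssim a$. The row sum at $u$ is then bounded by finitely many terms
$$CaH\Big(\int e^{-cd^2}\kappa(e,e')\Big)^{3/5}.$$
If $e$ and $e'$ are different variables, the integral is $\lesssim q_{k_0+1}(u)$.

Otherwise the $\delta$ line closes the leg, and one needs $\int g(v-u)\kappa(v,v)\,dv$. Here the form of the environment matters: $1-w\le(1-w')+(1-w'')$, with $w',w''\ge w$. In the term with $w'$, bound the heat kernel of the second half by a constant. This leaves $(g*q_1)(u)$. In the term with $w''$, let $b$ be the midpoint of the leg and use $g(v-u)p_{1/2}(v-b)\lesssim p_{k_0+1/2}(b-u)$. This leaves at most the probability that leg $k_0+1$ is flagged.

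In all cases the row sum is $\lesssim aH\,q_{k_0+1}^{3/5}$, so $B_1$ is admissible.

### 3. The kernel $B_2$

Use $R-R_w=\theta R_w\kappa R$, Lemma 1 and Eq. (A3). The row sum at $u$ is at most $C\int\psi(b'-u)\,d\mu(b,b')$, where
$$\psi=aG+gs,\qquad d\mu=\theta\,(P^{k_0}R_w)(u,b)\,\kappa(b,b')\,db\,db'.$$
Consider a walk from $u$ that makes $k_0$ unflagged steps and then makes each further step with probability $\theta$, stopping otherwise. Then $\mu$ is the law of the endpoints of its first flagged leg. It has mass at most one and density $\lesssim Hp_1(b-b')$.

Put $\alpha_\ell=1/\ell+L^{-1}\ln(2/m\ell)$ and $n_\ell=\alpha_\ell/(\ell^2h_{\ell^2})$. Equation (A1) gives
$$\sum_{k\ge\ell^2}\theta^kh_k\lesssim\alpha_\ell,\qquad \sup_{|x|\ge\ell/4}\psi(x)\lesssim a\alpha_\ell,\qquad 1\lesssim n_\ell\lesssim\ell H,\qquad \alpha_\ell n_\ell\lesssim\frac\chi\ell.\tag{B4}$$
The last bound uses $\ln^2(2/m\ell)\lesssim1/(m\ell)$. The key estimate is
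$$\mu(|b-u|\le\ell)\lesssim n_\ell\,q_{j_\ell}(u).\tag{B5}$$

To prove it, let the walk continue after a flag. The left side is at most the probability that some flagged leg starts in the ball $|b-u|\le\ell$. Decomposed by the last such leg, this probability is
$$\sum_{k\ge0}\theta^k\int_{|b-u|\le\ell}p_{k_0+k}(b-u)\,e(b)\,db,$$
with a function $e\ge0$ independent of $k$. The terms $k<2\ell^2$ sum to at most $q_{j_\ell}(u)$. Among them, the terms $k\ge\ell^2$ sum to at least $c\ell^2h_{\ell^2}\int e$, by Eq. (A1). The terms $k\ge2\ell^2$ sum to at most $C\alpha_\ell\int e\lesssim n_\ell q_{j_\ell}(u)$. This proves Eq. (B5).

Now divide the $b$ integration into the shells $\ell/2<|b-u|\le\ell$, taking the full ball for $\ell=1$. In each shell, the part with $|b'-u|\ge\ell/4$ contributes $\lesssim a\chi q_{j_\ell}/\ell$, by Eqs. (B4) and (B5).

On the rest of the shell, $|b-b'|\ge\ell/4$ unless $\ell=1$. The density bound gives $\int\psi^{5/2}d\mu\lesssim a^{5/2}H^{7/2}e^{-c\ell^2}$ there. By Hölder's inequality and Eq. (B5), this part contributes $\lesssim a\chi e^{-c\ell^2}q_{j_\ell}^{3/5}$.

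Outside the largest shell, the same two estimates apply with the mass bounded by one, and give $Ca\chi m$. The row sum is therefore at most
$$Ca\chi\Big(m+\sum_\ell\frac{q_{j_\ell}}\ell+\sum_\ell e^{-c\ell^2}q_{j_\ell}^{3/5}\Big).$$
By Eq. (B2), $B_2$ is admissible.

### 4. The kernels $B_3$ and $B_4$

Terms in which a $\delta$ line joins the two vertices are negligible by Lemma 2(i). In the other terms, integrate over $b,b',v,v'$ with Eqs. (A3) and (A4). Up to negligible kernels,
$$B_3(u_1,y)\lesssim a^2\int g(u_1-u_2)\,\kappa(u_1,u_2)^{3/5}\,G(u_2-y)^3,$$
$$B_4(u_1,y)\lesssim a^2\int g(u_1-u_2)\,G(u_2-u)^2\,(R-R_w)(u_2,u)\,g(u-y).$$
The row sum of $B_3$ is $\lesssim a^2\|G\|_3^3\,q_1^{3/5}\lesssim a\chi\,q_1^{3/5}$.

For the other three sums, put two factors $G$ in $L^{4/3}$ and expand the remaining factor in $k$. For $B_4$ use
$$\|(P^k-P_w^k)(x,\cdot)\|_4\le h_k^{3/4}q_k(x)^{1/4}$$
and its time reverse. In the column sum of $B_3$, the $u_1$ integral is $\lesssim q_1^*(u_2)^{1/4}$, and
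$$\|p_k(\cdot-y)\,(q_1^*)^{1/4}\|_4\le h_k^{3/4}q^*_{k+1}(y)^{1/4}.$$
Each of the three sums is thus at most
$$Ca^2\|G\|_{8/3}^2\sum_{k\ge1}\theta^kh_k^{3/4}q_{k+k_0}^{1/4},$$
with $q^*$ in place of $q$ for columns. By Eqs. (A1), (A2) and (B2), the bracket of this function is at most
$$Ca^2\chi^2m^{-3/4}\sum_{k\ge1}\theta^{k/2}k^{-7/8}\lesssim a^2\chi^2/m\le a\chi.$$
Hence all of $B$ is admissible, and Lemma 3 controls the second term of Eq. (A10).

### 5. The kernel $D$

The kernel $D$ is translation invariant and even, has integral zero, and obeys the bounds (A6). So $D*p_k$ is an integral of $D$ against second differences of $p_k$. Taylor's formula gives
$$|D*p_k|(x)\lesssim\int|D(y)|\min(1,|y|^2/k)\,[p_{2k}(x)+p_{2k}(x+y)+p_{2k}(x-y)]\,dy.$$
In the term $a^2G^3$, use $\min(1,|y|^2/k)\le|y|^{1/2}k^{-1/4}$ and Eq. (A2). Then
$$d_k:=\int|D(y)|\min(1,|y|^2/k)\,dy\lesssim\frac{a\chi}k+\frac{a^2\chi^2}{m^{1/2}k^{1/4}}.$$
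For $J=|D*R|$ this yields, with Eq. (B3) in the second line,
$$\|J\|_1\lesssim a\chi+\sum_{k\ge1}\theta^kd_k\lesssim a\chi\ln(2/m)+\varepsilon^2\lesssim\varepsilon,$$
$$\|R*J\|_\infty\lesssim a\chi H+\chi\sum_{k\ge1}\theta^{k/2}k^{-1/2}d_k\lesssim a\chi^2.$$

Finally, $R_w=R-\theta R\kappa R_w$ gives $|DR_w|\le J(1+\theta\kappa R_w)$. The column sums of $\theta\kappa R_w$ are killing probabilities of the reversed walk, so they are at most one. Thus $|DR_w|$ has column sums at most $2\|J\|_1$, and $R_w|DR_w|\le2\|R*J\|_\infty$. This completes the proof of the proposition. ∎

## References

[1] G. Alber, *Thermodynamic properties of confined interacting Bose gases – a renormalization group approach*, arXiv:cond-mat/0006130.

[2] G. Baym, J.-P. Blaizot, M. Holzmann, F. Laloë and D. Vautherin, Phys. Rev. Lett. **83**, 1703 (1999).

[3] P. Arnold and G. Moore, Phys. Rev. Lett. **87**, 120401 (2001); V. A. Kashurnikov, N. V. Prokof'ev and B. V. Svistunov, Phys. Rev. Lett. **87**, 120402 (2001).

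[4] S. Lammers, I. Boettcher and C. Wetterich, Phys. Rev. A **93**, 063631 (2016); F. Delfino and E. Vicari, arXiv:1706.08304.

[5] N. Prokof'ev, O. Ruebenacker and B. Svistunov, Phys. Rev. Lett. **87**, 270402 (2001).

[6] M. Napiórkowski, R. Reuvers and J. P. Solovej, Commun. Math. Phys. **360**, 347 (2018).

[7] R. Seiringer and D. Ueltschi, Phys. Rev. B **80**, 014502 (2009).

[8] P. T. Nam, T. T. Nguyen, I. Stuhl and Y. Suhov, *A refined upper bound on the critical temperature for dilute Bose gases*, arXiv:2611.21916.

[9] K. Huang, Phys. Rev. Lett. **83**, 3770 (1999).

[10] D. C. Brydges, J. Fröhlich and A. D. Sokal, Commun. Math. Phys. **91**, 141 (1983).

[11] D. Weitz, *Counting independent sets up to the tree threshold*, Proc. STOC 2006; M. Michelen and W. Perkins, *Analyticity for classical gasses via recursion*, Commun. Math. Phys. **399**, 367 (2023).

[12] J. Ginibre, in *Statistical Mechanics and Quantum Field Theory*, edited by C. DeWitt and R. Stora (Gordon and Breach, 1971).
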